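\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\lcs}{lcs}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\bin}{bin}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pow}{pow}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\asg}{asg}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\setlist{topsep=4pt,itemsep=2pt}
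\title{Fine-Grained Hardness of Approximating Edit Distance\\ Within Any Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove barriers for approximating edit distance that hold for every constant factor, already on binary strings. For each integer $\alpha\ge1$, a deterministic $\alpha$-approximation in $O(N^{1+1/(25\alpha^2)})$ time on strings of length $N$ would imply that $\ENP$ is not contained in nonuniform $\mathsf{NC}$. Randomized algorithms achieve factor $1+\varepsilon$ in $N^{1+o(1)}$ time. Derandomizing them therefore requires new circuit lower bounds, whatever constant factor one is willing to lose. For the closest pair between two lists of $n$ strings, the hardness extends to randomized algorithms: an $\alpha$-approximation in $n^{1+1/(25\alpha^2)}$ time, up to a polynomial in the string length, would refute randomized $\mathsf{NC}$-SETH.

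The triangle inequality stops the usual reductions at factor three. We pass this limit by placing the assignments of a circuit on the edges of a sparse algebraic graph. An interactive proof checks an edge and remains sound against signed combinations of several edges. Nested cyclic shifts turn this proof into strings.
\end{abstract}

\section{Introduction}

The edit distance $\ed(X,Y)$ is the least number of insertions, deletions and substitutions that turn $X$ into $Y$. An $\alpha$-approximation of a distance $D$ is a value in $[D,\alpha D]$.

Dynamic programming finds the distance between two strings of length $N$ in $O(N^2)$ time. Randomized approximation is much faster. Chakraborty et al.~\cite{CDGKS} obtained a constant factor in strongly subquadratic time. Andoni and Nosatzki~\cite{AN} obtained time $O(N^{1+\eta})$ for every $\eta>0$, with a factor depending on $\eta$. A recent scheme~\cite{OAIscheme} achieves factor $1+\varepsilon$ in expected time $N^{1+o(1)}$.

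For other alignment measures, matching such results deterministically would prove new circuit lower bounds. This was shown for the longest common subsequence (LCS) over large alphabets~\cite{AB,AR,CGLRR}. Wang~\cite{Wang} showed it for dynamic time warping (DTW) over three symbols, even with a polynomial approximation factor. Edit distance has resisted this approach: Wang and Gorbachev~\cite{Gorbachev} both note the lack of a fine-grained lower bound at any fixed factor above one.

One obstacle is that edit distance satisfies the triangle inequality, which limits reductions of the usual form to a gap of three. Is there a barrier at an arbitrarily large constant factor? We show that there is one against almost-linear time.

\subsection{Our results}

\paragraph{Two strings.}
The class $\ENP$ consists of the languages decided in time $2^{O(v)}$ on inputs of length $v$, with an $\mathsf{NP}$ oracle. All circuits are nonuniform and have fan-in two.

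\begin{theorem}\label{thm:two}
Let $\alpha\ge1$ be an integer. Suppose that a deterministic algorithm $\alpha$-approximates the edit distance of two binary strings of length $N$ in $O(N^{1+1/(25\alpha^2)})$ time. Then, for every $\gamma<1/2$, some language in $\ENP$ has no circuits of polynomial size and depth $O(v^\gamma)$. In particular, $\ENP$ is not contained in nonuniform $\mathsf{NC}$.
\end{theorem}

The theorem applies to every deterministic constant-factor algorithm with running time $N^{1+o(1)}$. It also constrains the tradeoff of Andoni and Nosatzki: a deterministic version with time $O(N^{1+\eta})$ must have factor $\Omega(\eta^{-1/2})$ or prove these lower bounds. To our knowledge, even $\ENP\not\subseteq\mathsf{NC}^1$ is open. We know of no way to derive it from the recently announced subexponential algorithm for $k$-SAT~\cite{OAIeth}.

\paragraph{Closest pair.}
Given two lists of strings, the closest pair problem asks for the smallest edit distance between a string of the first list and a string of the second.

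\begin{theorem}\label{thm:pair}
Let $\alpha\ge1$ be an integer. Suppose that a bounded-error randomized algorithm $\alpha$-approximates closest pair on two lists of $n$ binary strings of length $L$ in $n^{1+1/(25\alpha^2)}L^{O(1)}$ time. Then there is $\delta>0$ such that, for every $\gamma<1/2$, satisfiability of polynomial-size circuits with $v$ variables and depth $v^\gamma$ can be decided in randomized time $O(2^{(1-\delta)v})$. Strings of length $L=n^{o(1)}$ suffice.
\end{theorem}

The conclusion contradicts the randomized form of $\mathsf{NC}$-SETH~\cite{AHVW}, which denies such a saving already at polylogarithmic depth.

Our bounds are superlinear, with an exponent that approaches one as $\alpha$ grows. They do not decide whether some deterministic constant-factor algorithm runs in strongly subquadratic time, which is another question of~\cite{Gorbachev}.

\subsection{Related work}

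Abboud and Backurs~\cite{AB} introduced the connection between deterministic approximation and circuit lower bounds. Their results for edit distance concern factors that tend to one. Abboud and Rubinstein~\cite{AR} and Chen et al.~\cite{CGLRR} simulated interactive proofs by LCS over large alphabets. This simulation and the cyclic list alignments of~\cite{AB,Wang} are our starting points. Mao and Rubinstein~\cite{MR} used the LCS barrier to separate randomized from deterministic approximation.

Rubinstein~\cite{Rubinstein} proved conditional hardness of closest pair under edit distance in time $n^{2-\delta}$, at a factor $1+\varepsilon$ with $\varepsilon$ depending on $\delta$. Ko and Song~\cite{KoSong} discuss the obstacle at factor three for $\ell_\infty$. Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ} removed short cycles from hard instances to obtain superlinear bounds for distance oracles of large stretch. Our use of a sparse graph has the same motivation.

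Our construction draws on several known ideas. Shifted and recursively shifted strings appear in the lower bounds of~\cite{AK,AKO}. Lemma~\ref{lem:game} is close to the tagged rows and the marked-payload lemma of~\cite{OAIembed}, and Lemma~\ref{lem:binary} uses the delimiter code from that paper. Lemma~\ref{lem:small} resembles the nearest-codeword gadgets of~\cite{ABSS}. Our graph follows the algebraic constructions of graphs without short cycles~\cite{Margulis,LU}. The interactive proof combines~\cite{LFKN,GKR,Thaler} with the square-root protocol of~\cite{AW}. Soundness against sums of several proofs was used by Khot and Saket~\cite{KS}. The main new step is Proposition~\ref{prop:verify}, which makes such a proof sound against short walks between two separately encoded inputs.

\section{Technical overview}

\subsection{Assignments as edges}

The usual reduction splits the variables of a circuit into two halves and encodes each half-assignment by a string. Satisfying pairs are at distance at most $\tau$. If $(a,b')$, $(a',b')$ and $(a',b)$ are satisfying, then $a$ and $b$ are within $3\tau$, whether or not $(a,b)$ is satisfying.

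We instead identify assignments with the edges of a sparse bipartite graph. Each side has $n$ vertices, and there are $n^{1+\Omega(1/K^2)}$ edges for a constant $K$ of our choice. Every vertex receives a string of length $n^{o(1)}$. The endpoints of a satisfying edge are within distance $\tau$. If no edge is satisfying, all cross distances are $\Omega(K\tau)$. An algorithm that runs in time close to $n$ then beats exhaustive search over the edges.

\subsection{From games to strings}

Concatenating strings over disjoint alphabets averages their distances, which simulates a public coin. Now let both strings be long periodic lists of blocks. An alignment can shift one list by any $s$ smaller than the period, at negligible cost. It then compares block $u$ with block $u+s$. This simulates a prover's message $s$, given to two players as the shares $u$ and $u+s$. Neither player learns the message.

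Nesting these operations simulates a protocol with many rounds. At the end, the players hold two vertices of a constant-size graph, and the alignment pays for a path between them.

\subsection{Soundness against short walks}

The triangle inequality reappears in that last graph. A cheating alignment may use a walk of up to $K$ edges, which amounts to a signed combination of $K$ proofs. It may choose this walk after seeing every coin. We must show that the ingredients of the walk were fixed earlier.

For the prover's messages, we share the first $2K-1$ powers of each message. These power sums determine a signed combination of $K$ messages before the next coin is drawn.

The edges being checked are too long to send. Our vertices are matrices of polynomials, and the last graph sees only their values at a random point $r$. The graph is designed so that the first edge of a short non-backtracking walk can be read off from a quotient of two coefficients. Every such walk at the point $r$ is therefore obtained from one of $O_K(1)$ walks over a field of rational functions. These \emph{candidates} depend only on the two endpoints. Interpolation turns their edges into assignments, and the proof checks the circuit on those assignments.

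One application of this protocol leaves a graph with a much smaller description. Applying the same protocol repeatedly reduces that graph to constant size.

\section{Preliminaries}

Logarithms are to base two. The notation $O_K$ hides factors that depend only on $K$. The size of a Boolean circuit counts its inputs. A bipartite graph \emph{has circuit size $S$} if its vertices on each side are the bit strings of some fixed length and a circuit of size at most $S$ decides adjacency.

\subsection{Colored strings}

A \emph{colored symbol} is a pair $(c,b)$ of a color and a bit. Fix an integer $W\ge1$. Flipping the bit of a symbol costs $1$, and inserting or deleting a symbol costs $W$. For colored strings $X,Y$ of common length $L$, put
\[
 \lo(X,Y)=1-\frac{\lcs(X,Y)}L,\qquad
 \up(X,Y)=\frac{\text{least cost of turning $X$ into $Y$}}L .
\]
Here $\lcs$ is the length of a longest common subsequence. Always $\up(X,Y)\le2W$.

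\begin{lemma}\label{lem:binary}
Suppose that colors are $v$-bit strings and $W=2v+5$. Encode each symbol by
$\bin(c,b)=110\,c_10\,c_20\cdots c_v0\,b0$. Then
\[
 L\cdot\lo(X,Y)\le\ed(\bin(X),\bin(Y))\le L\cdot\up(X,Y).
\]
\end{lemma}
\begin{proof}
Codewords have length $W$, and a flip changes one of their bits. This gives the upper bound.

An optimal alignment cuts $\bin(Y)$ into consecutive pieces, one for each codeword of $\bin(X)$, whose costs sum to the distance. The pattern $11$ occurs only at the start of a codeword. A piece of cost zero is therefore a codeword of $\bin(Y)$ for the same symbol. These pieces form a common subsequence of $X$ and $Y$, and every other piece costs at least one.
\end{proof}

\subsection{Basic facts}

Let $F$ be a prime field of order $q$. A \emph{formal sum} is a finite $F$-linear combination $\mu=\sum_i a_i[p_i]$ of objects $p_i$. Its support consists of the objects with nonzero total coefficient. A map $c$ acts on it by $c\mu=\sum_i a_i[c(p_i)]$.

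\begin{lemma}\label{lem:powers}
A formal sum $\sum_i a_i[p_i]$ of polynomials in $F[w]$ with support of size at most $K$ is determined by the polynomials $\sum_i a_ip_i^e$ for $0\le e<2K$.
\end{lemma}
\begin{proof}
The difference of two such sums is supported on at most $2K$ distinct polynomials. Their Vandermonde matrix is nonsingular over $F(w)$.
\end{proof}

An \emph{arithmetic formula} has binary $+$ and $\times$ gates, and its leaves are affine functions of an input vector $x$ over $F$. Any Boolean function $f$ of a single coordinate $u$ has a formula of depth $O(\log q)$, namely $\sum_{c:f(c)=1}(1-(u-c)^{q-1})$. We use the sum-check protocol for formulas~\cite{LFKN,GKR,Thaler} in the following form.

\begin{lemma}\label{lem:chain}
Let $\Psi$ be an arithmetic formula of depth at most $d$. There is $J=O(d^2)$, depending only on $d$, with the following property. For $r_1,\dots,r_J\in F$, there are maps $c_1,\dots,c_J$, an affine function $A$, and, for each input $x$, polynomials $p^x_1,\dots,p^x_J\in F[w]$ of degree at most three, such that
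\[
 c_1(p_1^x)=\Psi(x),\qquad c_{j+1}(p^x_{j+1})=p^x_j(r_j),\qquad p_J^x(r_J)=A(x).
\]
The polynomial $p_j^x$ and the map $c_j$ do not depend on $r_j,\dots,r_J$. The map $c_j$ takes any polynomial of degree at most three to $F$ using $O(1)$ field operations.
\end{lemma}
\begin{proof}
Pad with gates $u+0$ and $u\times1$ to obtain a complete binary tree of depth $2d$ in which all gates on level $i$ apply the same operation $\circ_i$. Let $P_i$ be the multilinear extension of the values on level $i$, indexed by $\bits^i$. Thus $P_0=\Psi(x)$. For $\zeta\in F^i$,
\[
 P_i(\zeta)=\sum_{\omega\in\bits^i}Q(\omega),\qquad
 Q(\omega)=\eq(\zeta,\omega)\bigl(P_{i+1}(\omega,0)\circ_iP_{i+1}(\omega,1)\bigr),
\]
where $\eq$ is the multilinear extension of equality. The polynomial $Q$ has degree at most three in each variable.

We pass from $P_i(\zeta)$ to a value of $P_{i+1}$ in $i+1$ rounds. Each of the first $i$ rounds fixes one variable of $Q$ to the next $r_j$. Its polynomial $p$ is the sum of $Q$ over Boolean values of the later variables, and its map is $c(p)=p(0)+p(1)$. These rounds end with the value $Q(\zeta')$ at some point $\zeta'$. The last round uses $p(w)=P_{i+1}(\zeta',w)$ and $c(p)=\eq(\zeta,\zeta')(p(0)\circ_ip(1))$. After all levels we have a value of $P_{2d}$, which is affine in $x$.
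\end{proof}

\section{Encoding graph distances}

\subsection{Games}

\begin{definition}
A \emph{protocol} has two players, Alice and Bob, and a fixed sequence of steps. A step of \emph{size} $k$ gives $u\in\mathbb Z_k$ to Alice and $u'\in\mathbb Z_k$ to Bob. In a \emph{coin step}, $u=u'$ is uniformly random. A \emph{choice step} can be played in two ways:
\begin{enumerate}[label=(\roman*)]
\item A \emph{prover} picks $s\in\mathbb Z_k$. Then $u$ is uniformly random and $u'=u+s$.
\item An \emph{adversary} picks any pair $(u,u')$.
\end{enumerate}
The prover and the adversary know both inputs and all earlier steps. At the end, each player computes an output from that player's own input and received values.

A \emph{game} is a protocol whose outputs are colored strings of a fixed length $L_0$. Its \emph{upper value} is the least expected $\up$ of the outputs over all provers. Its \emph{lower value} is the least expected $\lo$ of the outputs over all adversaries.
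\end{definition}

\begin{lemma}\label{lem:game}
Consider a game with $m$ steps of sizes $k_1,\dots,k_m$, and an integer $R\ge2$. There are colored strings $X$, depending only on Alice's input, and $Y$, depending only on Bob's input, such that
\[
 \lo(X,Y)\ge(1-1/R)^m\cdot(\text{lower value}),\qquad
 \up(X,Y)\le(\text{upper value})+2Wm/R .
\]
They have a common length, which is independent of the inputs and at most $L_0R^{2m}\prod_jk_j$. A coin step multiplies the number of colors by its size, and a choice step multiplies it by $R$.
\end{lemma}
\begin{proof}
We induct on $m$. Let the first step have size $k$. Let $x_u$ and $y_{u'}$ be the strings, of length $L$, for the rest of the game after the players receive $u$ and $u'$. Write $x^{(i)}$ for $x$ with the tag $i$ appended to every color. We define $X$ from the strings $x_u$, and $Y$ in the same way from the strings $y_{u'}$.

For a coin step, take $X=x_0^{(0)}\cdots x_{k-1}^{(k-1)}$. Different tags cannot match, so $\lo(X,Y)$ is the average of $\lo(x_u,y_u)$. Editing each block separately shows that $\up(X,Y)$ is at most the average of $\up(x_u,y_u)$.

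For a choice step, form the \emph{groups} $G_u=x_u^{(1)}\cdots x_u^{(R)}$ and take
\[
 X=(G_0G_1\cdots G_{k-1})^R .
\]
Each string has $Rk$ groups and $R^2k$ blocks. Given $0\le s<k$, delete the last $s$ groups of $X$ and insert the first $s$ groups of $Y$. Compare the remaining groups in order. This gives
\[
 \up(X,Y)\le\frac{2W}R+\frac1k\sum_u\up(x_u,y_{u+s}).
\]

For the lower bound, fix a common subsequence. Call a block of $X$ \emph{split} if it has matches in two blocks of $Y$. Those two blocks have the same tag, so they lie in different groups. By monotonicity, each boundary between groups of $Y$ is straddled by the matches of at most one block of $X$. Hence fewer than $Rk$ blocks are split. Every other block has at least $L\min_{u,u'}\lo(x_u,y_{u'})$ unmatched symbols. Thus
\[
 \lo(X,Y)\ge(1-1/R)\min_{u,u'}\lo(x_u,y_{u'}).
\]
These averages and minima are the recurrences for the two values of the game.
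\end{proof}

Each symbol of $X$ is a tagged symbol from one of Alice's possible outputs. Writing $X$ thus takes at most one computation of an output per symbol, and likewise for $Y$.

\begin{lemma}\label{lem:small}
Let $\Gamma$ be a bipartite graph with $n$ vertices on each side. Alice holds a left vertex $a$, and Bob holds a right vertex $b$. For every $K$, there is a game with $n^2$ choice steps of size two and output length $n^2+K$ that satisfies the following. If $a,b$ are adjacent, its upper value is at most $1/(n^2+K)$. If $\dist(a,b)>K$, its lower value is at least $K/(n^2+K)$.
\end{lemma}
\begin{proof}
The steps give the players vectors $u,u'\in\mathbb F_2^{n^2}$, indexed by the left--right pairs. Let $\partial u$ be the vector of degree parities in the subgraph formed by the edges $i$ of $\Gamma$ with $u_i=1$. Alice outputs the symbols $(i,u_i)$ for all pairs $i$. She appends $K$ symbols with bit zero and new colors $(j,\partial u+\mathbf 1_a)$, for $j=1,\dots,K$. Bob does the same with $u'$ and $b$. Only equal positions can match.

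If $a,b$ are adjacent, the prover makes $u+u'$ the indicator of their edge. One flip then suffices.

Suppose $\dist(a,b)>K$. If $\partial(u+u')\ne\mathbf1_a+\mathbf1_b$, the last $K$ positions differ. Otherwise the support of $u+u'$ contains a path from $a$ to $b$, so more than $K$ of the first $n^2$ positions differ.
\end{proof}

\subsection{A graph whose short walks can be decoded}\label{sec:graph}

Fix $K\ge2$, and put $k=K+1$ and $\kappa=2k(k+1)$. For a commutative ring $\cR$, let $G(\cR)$ be the group of $2\times2$ matrices over $\cR[z]/(z^{k+1})$ that are congruent to $I$ modulo $z$. A \emph{coefficient} of such a matrix is the coefficient of some $z^j$, $0\le j\le k$, in one of its entries. For $t\in\cR$, define
\[
 M_+(t)=\begin{pmatrix}1&zt\\0&1\end{pmatrix},\qquad
 M_-(t)=\begin{pmatrix}1&0\\zt&1\end{pmatrix},\qquad
 \phi(t)=M_+(t)M_-(t).
\]
The bipartite graph $\Lambda(\cR)$ has a copy of $G(\cR)$ on each side. It joins the left vertex $f$ to the right vertex $f\phi(t)$ for every $t\in\cR$. We write this edge as $(f,t)$ and call $t$ its \emph{label}. The endpoints determine the label. A walk is non-backtracking exactly when its consecutive labels differ.

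\begin{lemma}\label{lem:first}
Let $\cR$ be a field. Consider a nonempty non-backtracking walk of length at most $K$ from $f$ to $f'$ in $\Lambda(\cR)$. Up to sign, its first label is a quotient of two coefficients of $f^{-1}f'$, with nonzero denominator.
\end{lemma}
\begin{proof}
Let the labels be $t_1,\dots,t_j$, and suppose first that $f$ is a left vertex. Then
\[
 P:=f^{-1}f'=\phi(t_1)\phi(t_2)^{-1}\phi(t_3)\cdots
   =M_+(t_1)\,M_-(t_1-t_2)\,M_+(t_3-t_2)\cdots .
\]
The last product has $j+1\le k$ factors, so reduction modulo $z^{k+1}$ loses nothing. Its last parameter is $\pm t_j$, and all parameters strictly between the first and the last are nonzero. Drop the last factor if $t_j=0$. We obtain $P=M_+(t_1)Q$, where $Q$ is an alternating product of $n$ factors with nonzero parameters that starts with $M_-$.

If $n=0$, then $t_1=[z^1]P_{12}/[z^0]P_{22}$. Otherwise take the standard basis vector $e_c$ that is moved by the last factor of $Q$, and apply the factors from right to left. Each factor makes the degree of the coordinate it changes one larger than the degree of the other coordinate. Hence $\deg Q_{2c}=n$ and $\deg Q_{1c}=n-1$. Since $P_{2c}=Q_{2c}$ and $P_{1c}=Q_{1c}+zt_1Q_{2c}$, we have
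\[
 t_1=[z^{n+1}]P_{1c}\big/[z^n]P_{2c}.
\]
If $f$ is a right vertex, then $P=M_-(-t_1)M_+(t_2-t_1)\cdots$. The same argument with the two coordinates exchanged recovers $-t_1$.
\end{proof}

\paragraph{Polynomial vertices.}
Let $\ell\ge2$, let $F$ have prime order $q>2k\ell$, and let $E$ be its extension of degree $\ell$, with a fixed basis over $F$. Define
\[
 \cT=\{T\in E[w]:\deg T<\ell\},\qquad
 \cG=\Bigl\{I+\sum_{j=1}^kg_jz^j:\ g_j\in E[w]^{2\times2},\ \deg g_j<j\ell\Bigr\}.
\]
We identify $\cT$ with $F^{\ell^2}$ and $\cG$ with $F^{\kappa\ell^2}$. If $g\in\cG$ and $T\in\cT$, then $g\phi(T)\in\cG$. Substituting $w=r$ for $r\in F$ maps the edge $(g,T)$ to the edge $(g(r),T(r))$ of $\Lambda(E)$.

\begin{lemma}\label{lem:select}
There is a protocol of $\kappa\ell^2$ choice steps of size $q$ that gives $g\in\cG$ to Alice and $h\in\cG$ to Bob. For every $T\in\cT$, a prover can ensure that $g$ is uniform and $h=g\phi(T)$.
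\end{lemma}
\begin{proof}
Use one step per coordinate, in increasing order of the power of $z$. The coefficient of $z^j$ in $g\phi(T)-g$ depends only on $T$ and $g_1,\dots,g_{j-1}$. The prover therefore knows each required difference in time.
\end{proof}

The \emph{view} of an edge $(f,t)$ of $\Lambda(E)$ lists $t$ and the $4k$ coefficients of positive powers of $z$ in $f$, expanded in the basis of $E$. It is a vector in $F^{(4k+1)\ell}$. For an edge over $E[w]$ or $E(w)$, the same expansion gives a view with entries in $F[w]$ or $F(w)$.

\begin{lemma}\label{lem:candidates}
For all $g,h\in\cG$, there are $O_K(1)$ walks in $\Lambda(E(w))$, called \emph{candidates}, and a nonzero $B\in F[w]$ of degree $O_K(\ell^2)$, with the following properties. Each candidate starts at the left vertex $g$ and has length at most $K$.
\begin{enumerate}[label=(\roman*)]
\item Every entry in the view of a candidate edge is a polynomial of degree $O_K(\ell^2)$ divided by $B$.
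\item Let $r\in F$ satisfy $B(r)\ne0$. Every non-backtracking walk of length at most $K$ from the left vertex $g(r)$ to the right vertex $h(r)$ in $\Lambda(E)$ arises from a candidate by substituting $w=r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take all walks of length at most $K$ from $g$ that obey this rule: from the current vertex $f$, the next label is plus or minus a quotient of two coefficients of $f^{-1}h$. Each step has $O_K(1)$ options.

All labels and coefficients along these walks result from $O_K(1)$ field operations on the coefficients of $g$ and $h$. They are quotients of polynomials in $E[w]$ of degree $O_K(\ell)$. Multiply all their denominators, and let $B$ be the product of the $\ell$ Galois conjugates of the result. Then $B\in F[w]$, and (i) holds.

For (ii), suppose that a prefix of the given walk arises from a candidate ending at $f$. By Lemma~\ref{lem:first}, the next label is a signed quotient of two coefficients of $f(r)^{-1}h(r)$, with nonzero denominator. The corresponding coefficient of $f^{-1}h$ is then nonzero. The corresponding signed quotient extends the candidate and has the right value at $r$.
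\end{proof}

\subsection{Verifying an edge}

\begin{proposition}\label{prop:verify}
Let $\Psi\colon\cG\times\cT\to F$ be given by an arithmetic formula of depth at most $d$. Alice holds $(g,y)\in\cG\times F$, and Bob holds $(h,y')\in\cG\times F$. There is a protocol with $O_K(d^2+\ell)$ steps of size $q$, starting with a coin $\xi$, whose outputs $a,b$ are a left and a right vertex of a graph $\Gamma'$. This graph depends only on $\Psi$ and the coins, and has circuit size $O_K((d^2+\ell^{1.6})\log^2q)$. The protocol has these properties.
\begin{enumerate}[label=(\roman*)]
\item If $h=g\phi(T)$ and $y'-y=\Psi(g,T)$ for some $T\in\cT$, a prover can always make $a,b$ adjacent.
\item There is a list $\mathcal L(g,h,\xi)$ of $O_K(1)$ sequences, each of at most $K$ points of $\cG\times\cT$, that does not depend on $\Psi,y,y'$. Against every adversary, with probability $1-O_K((d^2+\ell^3)/q)$, either $\dist_{\Gamma'}(a,b)>K$ or some sequence $(x_i)$ in the list satisfies
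\[
 y'-y=\sum_i(-1)^{i-1}\Psi(x_i).
\]
\end{enumerate}
The sequence of steps depends only on $K,d,\ell,q$. The outputs and the circuit for $\Gamma'$ are computable in time $2^{O(d)}q^{O_K(\ell)}$.
\end{proposition}

\begin{proof}
\emph{True messages.}
Put $H=\{\xi,\xi+1,\dots,\xi+k\ell-1\}\subseteq F$. Let $V$ be a view over $F(w)$ with no pole in $H$. Interpolate each entry on $H$ by a polynomial of degree below $k\ell$, and discard the terms that exceed the degree bounds of $\cG$ and $\cT$. This gives a point $x(V)\in\cG\times\cT$ that is linear in the values $(V(u))_{u\in H}$. If $V$ is the view of $(g,T)\in\cG\times\cT$, then $x(V)=(g,T)$.

Apply Lemma~\ref{lem:chain} to $\Psi$, and put $p_j^V=p_j^{x(V)}$ for $j\le J$. Since $A$ is affine, there are $A_0\in F$ and a vector $\lambda(w)$ of polynomials of degree below $k\ell$ such that, for all $V$,
\[
 A(x(V))=A_0+\sum_{u\in H}\langle\lambda(u),V(u)\rangle .
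\]
They depend only on $\Psi,\xi,r_1,\dots,r_J$. We add one round by setting
\[
 p^V_{J+1}=\langle\lambda,V\rangle\in F(w),\qquad c_{J+1}(p)=A_0+\sum_{u\in H}p(u).
\]
Then
\begin{equation}\label{eq:true}
 c_1(p_1^V)=\Psi(x(V)),\qquad c_{j+1}(p^V_{j+1})=p^V_j(r_j)\quad(1\le j\le J).
\end{equation}

\emph{The protocol.}
Let $\Delta_j=4$ for $j\le J$, and let $\Delta_{J+1}=2k\ell$. For a polynomial $p$ of degree below $\Delta_j$, write $\pow(p)=(p,p^2,\dots,p^{2K-1})$. We store its $e$-th component in $e\Delta_j$ coefficients.

After the coin $\xi$, run rounds $j=1,\dots,J+1$. Round $j$ has one choice step for each of these coefficients, giving a vector $\sigma_j$ to Alice and $\sigma_j'$ to Bob. It ends with a coin $r_j\in F$. Put $r=r_{J+1}$. The outputs are
\[
 a=(g(r),y,\sigma_1,\dots,\sigma_{J+1}),\qquad b=(h(r),y',\sigma'_1,\dots,\sigma'_{J+1}).
\]

The vertices of $\Gamma'$ are all tuples of this shape. Bit strings that encode no such tuple are isolated. A left vertex $(f,y,\sigma)$ is adjacent to a right vertex $(f',y',\sigma')$ if there are $t\in E$ and polynomials $p_j$ of degree below $\Delta_j$ satisfying:
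\begin{enumerate}[label=(E\arabic*)]
\item $f'=f\phi(t)$;
\item $\sigma'_j-\sigma_j=\pow(p_j)$ for all $j$;
\item $c_1(p_1)=y'-y$, and $c_{j+1}(p_{j+1})=p_j(r_j)$ for $j\le J$;
\item $p_{J+1}(r)$ is the inner product of $\lambda(r)$ with the view of $(f,t)$.
\end{enumerate}
Both $t$ and the $p_j$ can be read off from the two vertices. The checks use $O_K(d^2+\ell)$ operations in $F$, together with $O_K(1)$ products in $E$ or of polynomials of degree $O_K(\ell)$. Each such product takes $O_K(\ell^{1.6})$ operations in $F$ by Karatsuba multiplication and fast division~\cite{vzGG}. This gives the circuit size. The time bound allows for constructing $E$ by exhaustive search and for evaluating all constants in the checks.

\emph{Completeness.}
Let $V$ be the view of $(g,T)$. In round $j$, the prover uses the differences $\pow(p_j^V)$. The last polynomial has degree below $2k\ell$, and \eqref{eq:true} gives (E3). The other conditions hold with $t=T(r)$.

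\emph{The list and the bad events.}
Take the candidates and the polynomial $B$ from Lemma~\ref{lem:candidates}. The probability that $B$ has a zero in $H$ is $O_K(\ell^3/q)$. In that case, let the list be empty and count the run as bad. Otherwise, a candidate with edge views $V_1,V_2,\dots$ contributes the sequence $x(V_1),x(V_2),\dots$ to the list.

Consider round $j$ just before $r_j$ is drawn. By Lemma~\ref{lem:powers}, at most one formal sum of at most $K$ polynomials of degree below $\Delta_j$ has total coefficient one and power sums $\sigma'_j-\sigma_j$. Call it $\mu_j^*$ if it exists. Let $\mathcal P_j$ consist of its support and of the functions $p_j^V$ for all views $V$ of candidate edges. This set has size $O_K(1)$ and is fixed before $r_j$.

Count the run as bad if two distinct members of $\mathcal P_j$ agree at $r_j$, or if $B(r)=0$. This has probability $O_K(1/q)$ in each of the first $J$ rounds. In the last round, it has probability $O_K(\ell^2/q)$ by Lemma~\ref{lem:candidates}(i). The total is $O_K((d^2+\ell^3)/q)$.

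\emph{Soundness.}
Suppose that the run is not bad and that $\Gamma'$ has a walk of length at most $K$ from $a$ to $b$. Give its $i$-th edge the sign $(-1)^{i-1}$. The walk has odd length, so the signs sum to one. Let $\mu_j$ be the signed formal sum of the polynomials $p_j$ on these edges. Condition (E2) telescopes along the walk, which gives $\mu_j=\mu_j^*$. In particular, $\mu_j$ is supported on $\mathcal P_j$.

By (E1), the walk projects to a walk from $g(r)$ to $h(r)$ in $\Lambda(E)$. Repeatedly remove two consecutive traversals of the same edge. They have opposite signs, so this preserves the signed formal sum of the edges. By Lemma~\ref{lem:candidates}(ii), the resulting walk arises from a candidate. Let $V_1,V_2,\dots$ be the views of its edges, and put
\[
 \nu_j=\sum_i(-1)^{i-1}[p_j^{V_i}].
\]

Write $\ev_j$ for evaluation at $r_j$. This map is injective on $\mathcal P_j$. Condition (E4) and the equality of the signed edge sums give $\ev_{J+1}\mu_{J+1}=\ev_{J+1}\nu_{J+1}$. Hence $\mu_{J+1}=\nu_{J+1}$. If $\mu_{j+1}=\nu_{j+1}$, then (E3) and \eqref{eq:true} give
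\[
 \ev_j\mu_j=c_{j+1}\mu_{j+1}=c_{j+1}\nu_{j+1}=\ev_j\nu_j ,
\]
so $\mu_j=\nu_j$. By downward induction, $\mu_1=\nu_1$.

Finally, the first condition in (E3) telescopes along the walk. It shows that $y'-y$ is the sum of $c_1(p)$ weighted by the coefficients of $\mu_1$. Since $\mu_1=\nu_1$, equation \eqref{eq:true} turns this into $y'-y=\sum_i(-1)^{i-1}\Psi(x(V_i))$.
\end{proof}

\subsection{Graphs with small circuits}

We now apply the verification protocol repeatedly until Lemma~\ref{lem:small} becomes affordable.

\begin{proposition}\label{prop:graph}
For every $K\ge2$, there is $\beta>0$ with the following property. Let $\Gamma$ be a bipartite graph of circuit size $S$. Alice holds a left vertex $a$, and Bob holds a right vertex $b$. There is a game with $O_K(S)$ steps of size $O(S^3)$ such that:
\begin{enumerate}[label=(\roman*)]
\item if $a,b$ are adjacent, its upper value is at most $\beta$;
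\item if $\dist(a,b)>K$, its lower value is at least $\tfrac34K\beta$.
\end{enumerate}
The sequence of steps depends only on $K$ and $S$. The outputs have length $O_K(1)$, use a fixed set of $O_K(1)$ colors, and are computable in time $2^{O_K(S\log S)}$.
\end{proposition}

\begin{proof}
Let $S_*\ge8$ be a sufficiently large constant depending on $K$. For $S\ge S_*$, we give a protocol with $O_K(S)$ steps that replaces $\Gamma$ by a graph of circuit size $\lfloor S/2\rfloor$. A prover can keep adjacent vertices adjacent. Against any adversary, vertices at distance greater than $K$ keep this property with probability at least $1-1/S$.

Use a prime $q\in[S^3,2S^3]$ and $\ell=\lceil\sqrt S\rceil$. Read the first $S$ coordinates of $T\in\cT$ as bits, with every nonzero element standing for one. Call $T$ \emph{valid} if these bits are the gate values of an accepting computation of the adjacency circuit. A valid $T$ specifies an edge $(a_T,b_T)$ of $\Gamma$.

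The protocol first selects $g,h$ by Lemma~\ref{lem:select}. It then draws coins $\rho_0,\dots,\rho_S\in F$. Define $\pi(a')=\prod_i\rho_i^{a'_i}$ on left vertices and $\pi(b')=\rho_0\prod_i\rho_i^{b'_i}$ on right vertices, where $i\ge1$ ranges over the bit positions. Distinct vertices receive distinct monomials, each of degree at most $S$. Put
\[
 \Psi(g,T)=\begin{cases}\pi(b_T)-\pi(a_T),&T\text{ valid},\\0,&\text{otherwise.}\end{cases}
\]
Validity is a conjunction of $O(S)$ local conditions, so $\Psi$ has an arithmetic formula of depth $O(\log S)$. Run Proposition~\ref{prop:verify} with $y=\pi(a)$ and $y'=\pi(b)$. The resulting graph has circuit size $O_K(S^{0.8}\log^2S)\le\lfloor S/2\rfloor$.

If $a,b$ are adjacent, the prover takes $T$ from the accepting computation on $(a,b)$. It ensures $h=g\phi(T)$ and then uses Proposition~\ref{prop:verify}(i).

Suppose $\dist(a,b)>K$. The list $\mathcal L(g,h,\xi)$ is independent of $\rho$, because $g,h$ are selected first and $\xi$ is an independent coin. Fix a sequence $x_i=(f_i,T_i)$ in the list, and consider the formal sum
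\[
 Z=[b]-[a]-\sum_{i:\ T_i\text{ valid}}(-1)^{i-1}\bigl([b_{T_i}]-[a_{T_i}]\bigr).
\]
The valid $T_i$ specify at most $K$ edges, so these edges do not connect $a$ to $b$. On the component of $a$ that they span, the coefficients of $Z$ sum to $-1$. Thus $Z\ne0$. It follows that $y'-y-\sum_i(-1)^{i-1}\Psi(x_i)$ is a nonzero polynomial in $\rho$ of degree at most $S$. By the Schwartz--Zippel lemma, it vanishes with probability at most $S/q$. A union bound over the list and Proposition~\ref{prop:verify}(ii) bound the failure probability by $O_K(S^{3/2}/q)\le1/S$.

Repeat this protocol until the circuit size is below $S_*$. The sizes decrease geometrically, so there are $O_K(S)$ steps in all, and the total failure probability is at most $2/S_*\le1/4$. Each graph depends only on $\Gamma$ and the coins, so both players know it. Add isolated vertices to the last graph until each side has $2^{S_*}$ vertices. Finish with Lemma~\ref{lem:small}, which gives $\beta=1/(4^{S_*}+K)$.
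\end{proof}

\section{Hardness of approximation}

Fix an integer $\alpha\ge1$ and a constant $0<\gamma<1/2$. Put $K=2\alpha$, and take $\beta$ from Proposition~\ref{prop:graph}. The constant $\kappa$ of Section~\ref{sec:graph} is $2(2\alpha+1)(2\alpha+2)\le24\alpha^2$. Writing $\theta=\kappa/(\kappa+1)$, we have
\begin{equation}\label{eq:saving}
 \theta\Bigl(1+\frac1{25\alpha^2}\Bigr)<1 .
\end{equation}
Asymptotic notation in this section refers to $v\to\infty$, with $\alpha$ and $\gamma$ fixed.

\subsection{Encoding a circuit}

Let $C$ be a polynomial-size circuit with $v$ variables and depth at most $v^\gamma$. Choose
\[
 e=\lceil\log^2v\rceil,\qquad \text{a prime }q\in[v2^e,2v2^e],\qquad
 \ell=\Bigl\lceil\sqrt{v/((\kappa+1)e)}\Bigr\rceil .
\]
The space $\cG\times\cT$ has $(\kappa+1)\ell^2=(1+o(1))v/e$ coordinates. Since $\log q=(1+o(1))e$,
\[
 |\cG|=q^{\kappa\ell^2}=2^{(\theta+o(1))v}.
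\]

Represent the elements of $F$ by $0,\dots,q-1$. Reduce each coordinate of $x\in\cG\times\cT$ modulo $2^e$, concatenate the resulting $e$-bit strings, and keep the first $v$ bits. This defines an assignment $\asg(x)$, and every assignment occurs. For uniform $x$, each residue has probability at most $(1+1/v)2^{-e}$. There are at most $v$ coordinates, so each assignment has probability at most $3\cdot2^{-v}$.

\begin{proposition}\label{prop:circuit}
There is a game on inputs $g,h\in\cG$, with $v^{1-\Omega(1)}$ steps of size at most $q$, that satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item If $h=g\phi(T)$ and $C$ accepts $\asg(g,T)$ for some $T\in\cT$, its upper value is at most $\beta$.
\item If $C$ is unsatisfiable, its lower value is at least $(\tfrac32-o(1))\alpha\beta$ for all $g,h$.
\end{enumerate}
Its outputs have constant length, use $O(1)$ colors, and are computable in time $2^{o(v)}$.
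\end{proposition}
\begin{proof}
Unfold $C$ into a formula. Each of its variables is a Boolean function of one coordinate of $x$. Hence $\Psi(x)=C(\asg(x))$ has an arithmetic formula of depth $d=O(v^\gamma+\log q)$.

Run Proposition~\ref{prop:verify} with $y=0$ and $y'=1$. Its graph has circuit size
\[
 S=O\bigl((d^2+\ell^{1.6})\log^2q\bigr)\le v^{\max\{2\gamma,\,0.8\}+o(1)}.
\]
Then play the game of Proposition~\ref{prop:graph} on this graph. The bounds on the steps and the computation time follow, as does (i).

If $C$ is unsatisfiable, then $\Psi$ is identically zero. No signed sum of its values equals $y'-y=1$. The two vertices are therefore at distance greater than $K$ with probability $1-O((d^2+\ell^3)/q)=1-o(1)$. Proposition~\ref{prop:graph}(ii) gives (ii).
\end{proof}

\subsection{Closest pair}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Apply Lemma~\ref{lem:game} to this game with $W=2v+5$ and $R=v^3$. We obtain colored strings $X_g$ and $Y_h$, for $g,h\in\cG$, of a common length $L_1=2^{o(v)}$. They use $2^{o(v)}$ colors, which we name by $v$-bit strings. There are at most $v$ steps, so the losses in Lemma~\ref{lem:game} are $o(1)$.

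Encode the strings by Lemma~\ref{lem:binary}, and put $\tau=\tfrac65\beta L_1$. For large $v$, if $C$ is satisfiable, some cross pair has edit distance at most $\tau$. If $C$ is unsatisfiable, every cross pair has edit distance greater than $\alpha\tau$. An $\alpha$-approximation separates these cases.

Each list has $n=2^{(\theta+o(1))v}$ strings of length $n^{o(1)}$, and constructing the lists takes $n^{1+o(1)}$ time. By \eqref{eq:saving}, the total time is $O(2^{(1-\delta)v})$ for some $\delta>0$ that depends only on $\alpha$.
\end{proof}

\subsection{Two strings}

\begin{proposition}\label{prop:two}
Given $C$, one can deterministically construct two binary strings $X,Y$ of equal length and a threshold $\tau$ in time $2^{(\theta+o(1))v}$. For large $v$, they satisfy:
\begin{enumerate}[label=(\roman*)]
\item if $C$ accepts at least a $1-v^{-10}$ fraction of assignments, then $\ed(X,Y)\le\tau$;
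\item if $C$ is unsatisfiable, then $\ed(X,Y)>\alpha\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
Select $g,h$ by Lemma~\ref{lem:select}, and then play the game of Proposition~\ref{prop:circuit}. Again take $W=2v+5$ and $R=v^3$.

If $C$ is unsatisfiable, the lower value is at least $(\tfrac32-o(1))\alpha\beta$, whichever $g,h$ the adversary selects.

In case (i), $C$ rejects $\asg(g,T)$ for at most a $3v^{-10}$ fraction of the pairs $(g,T)$. Some fixed $T$ is therefore rejected for at most this fraction of the $g$. The prover uses this $T$ in Lemma~\ref{lem:select}. A rejected pair costs at most $2W$, so the upper value is at most $\beta+6Wv^{-10}=\beta+o(1)$.

The game has $m=O(v/\log^2v)$ steps, so $R^{2m}=2^{o(v)}$. The product of the step sizes is $|\cG|\cdot2^{o(v)}$. Lemma~\ref{lem:game} thus gives colored strings of length $L_2\le2^{(\theta+o(1))v}$, with losses $o(1)$. The selection steps are all choice steps, so there are still only $2^{o(v)}$ colors. Apply Lemma~\ref{lem:binary}, and put $\tau=\tfrac65\beta L_2$. Each symbol is computed in time $2^{o(v)}$.
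\end{proof}

\subsection{Circuit consequences}

We use the following criterion. A \emph{projection} replaces input variables by constants or by possibly negated variables.

\begin{theorem}[Ben-Sasson and Viola~\cite{BV}]\label{thm:bv}
Let $\mathcal C_v$ be a family of Boolean functions on $v$ variables with polynomial-size descriptions, efficiently closed under complementation and projections. Consider $v$-variable functions given as an AND of polynomially many three-input ORs of projections of functions in $\mathcal C_{v+O(\log v)}$. Suppose that a deterministic $2^v/v^{\omega(1)}$-time algorithm distinguishes such functions that accept every input from those that accept at most a $v^{-10}$ fraction of inputs. Then some language in $\ENP$ lies outside $\mathcal C_v$ for infinitely many $v$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose, for a contradiction, that every language in $\ENP$ has polynomial-size circuits of depth $O(v^{\gamma_0})$, where $0<\gamma_0<1/2$. The set of strings $\langle M\rangle01^j0x$ such that $M$ accepts $x$ within $2^j$ steps with a SAT oracle belongs to $\ENP$. Every language in $\ENP$ reduces to it by adding a prefix of length $O(|x|)$ that depends only on $|x|$. Hence one exponent $a$ serves the whole class: every language in $\ENP$ has circuits of size $O(v^a)$ and depth $O(v^{\gamma_0})$.

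Choose $\gamma_0<\gamma_1<\gamma<1/2$. Let $\mathcal C_v$ consist of the AND/OR circuits with literal or constant inputs, size at most $v^{a+1}$, and depth at most $v^{\gamma_1}$. Every language in $\ENP$ lies in $\mathcal C_v$ for all large $v$. Projections and De Morgan's laws preserve size and depth, so the family has the required closure properties.

Given an instance from Theorem~\ref{thm:bv}, balance its outer AND and complement it. For large $v$, the result has polynomial size and depth at most $v^\gamma$. It is either unsatisfiable or accepts at least a $1-v^{-10}$ fraction of assignments. Apply Proposition~\ref{prop:two} and run the assumed approximation algorithm. By \eqref{eq:saving}, this distinguishes the two cases deterministically in time $2^{(1-\Omega(1))v}$. Theorem~\ref{thm:bv} now gives a language in $\ENP$ outside $\mathcal C_v$ for infinitely many $v$, a contradiction.
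\end{proof}

\section*{AI assistance}
This paper and its proofs were produced by Claude, an AI system made by Anthropic. The proofs have not been machine-checked or independently refereed.

\end{document}
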